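# Scale invariance and regularity for variational problems in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study scale invariant elliptic Lagrangians of any order $k$ in any dimension $n>k$. We prove that bounded critical points in $W^{k,n/k}$ are Hölder continuous, provided the fundamental solutions of the principal part are smooth away from their pole. This condition holds for isotropic principal parts, for quadratic ones, and for all first order problems in dimensions two and three. In particular, all critical points of $\int|\nabla^ku|^{n/k}$ with values in a closed manifold are continuous. The proof uses neither conformal invariance nor an antisymmetric potential. It rests on a conservation law in the scale variable.

## 1. Introduction

Rivière [R] found that conformally invariant problems in two dimensions lead to systems with an antisymmetric potential. Such a potential yields a conservation law, and continuity follows. Lamm and Rivière [LR] carried this over to fourth order systems in four dimensions. In both cases the leading operator is a power of the Laplacian.

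For the $n$-Laplacian, antisymmetry does not imply continuity [MS], [Sc], and an anisotropic energy has no evident antisymmetric potential at all. One is led to ask which property of the Lagrangian is responsible for regularity. For a large class of problems we show that invariance under dilations is enough.

Let $1\le k<n$, $p=n/k$ and $p'=p/(p-1)$, and let $O\subset\mathbb R^m$ be open. We write $(z,\xi_1,\dots,\xi_k)$ for the variables $(u,\nabla u,\dots,\nabla^ku)$. A product of components of $\xi_{l_1},\dots,\xi_{l_d}$, with a coefficient smooth in $z\in O$, has *degree* $d$ and *weight* $l_1+\dots+l_d$. We call

$$L(z,\xi)=F\big(z,\mathcal D(z,\xi)\big)+R(z,\xi)\tag{1.1}$$

*admissible* if the following conditions hold.

- $\mathcal D$ is a polynomial of weight $k$ with values in a Euclidean space $\mathbb V$, and its linear part $\xi_k\mapsto \mathcal A(z)\xi_k$ is injective.
- $F(z,\zeta)$ is smooth for $\zeta\ne0$ and positively $p$-homogeneous in $\zeta$, with $F_{\zeta\zeta}>0$.
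- $R$ is a polynomial of weight $n$ whose monomials have degree at least $p+1$.

Put $L_0=\partial_zL$ and $L_l=\partial_{\xi_l}L$. A map $u\in W^{k,p}$ with values in a compact subset of $O$ is a *critical point* if

$$\sum_{l=0}^k\int L_l[u]\cdot\nabla^l\varphi=0\qquad\text{for all }\varphi\in C_c^\infty .\tag{1.2}$$

The *principal part* of $L$ is $F_0(z,\xi_k)=F(z,\mathcal A(z)\xi_k)$, and we set $X=\partial_{\xi_k}F_0$. We need one condition on it.

**(G)** For all $z\in O$ and $v\in\mathbb R^m$, the system $\operatorname{div}^kX(z,\nabla^kG)=0$ has a solution on $\mathbb R^n\setminus\{0\}$ of the form
$$G_{z,v}=v\log(1/|x|)+W_{z,v}(x/|x|),\qquad W_{z,v}\in C^\infty(S^{n-1}).$$

**Theorem 1.1.** *Let $L$ be admissible and satisfy (G). Then every critical point $u\in W^{k,n/k}(B^n,\mathbb R^m)$ with values in a compact set $\mathcal K\subset O$ is locally Hölder continuous.*

**Remark 1.2.** Without scale invariance, critical points can be discontinuous [F]. We do not know whether (G) can be dropped. It is automatic in the cases listed in Theorem 1.5.

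The conservation law behind Theorem 1.1 concerns the flux through annuli. Set
$$\ell(z,v)=\int_{S^{n-1}}F_0(z,\nabla^kG_{z,v}).$$
Let $H(z,Q)$ be its Legendre transform in $v$, and put $|Q|_z=H(z,Q)^{1/p'}$. This is a norm, possibly not symmetric.

Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline B_{1/2}$. Put
$$\chi_j=\chi(2^j\cdot),\qquad A_j=B_{2^{-j}}\setminus B_{2^{-j-1}},\qquad \mathbb A_T=\bigcup_{|i|\le T}A_i .$$
For a map $U$ let $z_j[U]$ be its mean on $A_j$, and let $Q_j[U]=\sum_{l\ge1}\int L_l[U]\,\nabla^l\chi_j\in\mathbb R^m$.

**Theorem 1.3.** *Let $L$ and $\mathcal K$ be as in Theorem 1.1. For $z$ near $\mathcal K$ and small $Q$ there are maps $U=U_{z,Q}$ and a function $I(z,Q)$, with $U_{z,0}\equiv z$ and $I(z,0)=0$, such that the following holds. For every $T$, if $b=|Q|^{1/(p-1)}>0$ is small enough, then $U$ is smooth on $\mathbb A_T$, and for $|i|\le T$ and $1\le l\le k$:*

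1. *$z_0[U]=z$, $Q_0[U]=Q$ and $U(2^{-i}\cdot)=U_{z_i[U],Q_i[U]}$.*
2. *$|x|^l|\nabla^lU|\lesssim b\lesssim|x|^k|\nabla^kU|$. If $\ell_v(z,v)=Q$, then $b^{-1}\nabla(U-G_{z,v})\to0$ smoothly on $\mathbb A_T$ as $b\to0$.*
3. *$U$ solves the Euler–Lagrange system on $\mathbb A_T$ up to an error $O(b^{2p})$, and*
$$I(z_i[U],Q_i[U])=I(z,Q)+O(b^{2p}).$$
4. *$|\partial_zI|\lesssim|Q|$ and $|\partial_Q(I-|Q|_z)|\lesssim b$. On $A_0\cup A_1$ we have $|\partial_z\nabla^lU|\lesssim b$ and $|\partial_Q\nabla^lU|\lesssim b^{2-p}$.*

*The constants in 2 and 4 do not depend on $T$.*

The main work is to transfer this law to weak solutions. Fix $s\in(p-\frac1k,p)$, so that $s>1$. For a ball $B$ of radius $r$ let $B^*=100B$, and write $g_B$ for the mean of a function $g$ on $B$. Define
$$a(B)=r^k\sup_{B'\supset B}\big((|\nabla^ku|^s)_{B'}\big)^{1/s},\qquad [\eta]_B=\max\Big(\sup_B|\eta|,\ c_0\max_{1\le l\le k}r^l\sup_B|\nabla^l\eta|\Big),$$
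where $B'$ runs over balls and $c_0>0$ is so small that $[\chi]_{B_1}=1$.

**Theorem 1.4.** *Let $L$ and $\mathcal K$ be as in Theorem 1.1. There are $\varepsilon,K>0$ with the following property. Let $u\in W^{k,p}_{loc}(\mathbb R^n)$ be constant outside a compact set, with $\|\nabla^ku\|_p\le\varepsilon$. Suppose that on a ball $B_0$ it is a critical point with values in $\mathcal K$. Then*
$$\Big|\int L_0[u]\,\eta\Big|\le K[\eta]_B\,a(B)^p$$
*whenever $B^*\subset B_0$ and $0\le\eta\in W^{k,\infty}$ vanishes outside $B$.*

A direct use of (1.2) gives this only with the exponent $p-1$. The gain of one power leads to Theorem 1.1. For maps into manifolds we obtain the following.

**Theorem 1.5.** *Let $N\subset\mathbb R^m$ be a smooth closed submanifold. Let $L$ be as in (1.1) for $z\in N$, with $\mathcal A(z)$ required to be injective only on tensors with values in $T_zN$. Assume one of the following:*

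*(a) on these tensors $F_0(z,\cdot)$ is invariant under the rotations of $\mathbb R^n$;*

*(b) $n=2k$ and $F(z,\cdot)$ is a quadratic form;*

*(c) $k=1$ and $n\le3$.*

*Then every critical point of $\int L[u]$ in $W^{k,n/k}(B^n,N)$ is locally Hölder continuous.*

Here the variations are $\pi(u+t\varphi)$, where $\pi$ is the nearest point projection onto $N$.

Case (a) contains $\int|\nabla^ku|^{n/k}$ and its intrinsic version, formed with covariant derivatives, for all $n>k$. Case (b) contains every polynomial Lagrangian of weight $2k$ with positive definite quadratic part, however anisotropic. Up to a null Lagrangian it contains both biharmonic energies of [LR].

For the standard energies with $p=2$, continuity is due to Hélein [H], Chang, Wang and Yang [CWY], Wang [W], and Gastel and Scheven [GS]. For $p\ne2$ there are results for symmetric targets [TW], [Str], and for $\int|(-\Delta)^{n/2p}u|^p$ with $p\le2$ [DS]. For general targets, even the case $\int|\nabla u|^n$ with $n\ge3$ is listed as open in [SS] and [Sc].

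That case illustrates Theorem 1.3. The maps $U$ may be taken to be geodesics composed with $\log(1/|x|)$, and $I$ is a power of the speed. Since the speed is constant, such a neck cannot die out with finite energy. A weak solution could a priori consist of an infinite tree of necks. The triangle inequality for $|\cdot|_z$ shows that flux cannot be lost at the branchings either, and we prove that all errors can be summed.

Several tools come from earlier work.

- Theorem 1.3 is a formal version of the centre manifold reduction for variational problems on cylinders [M].
- Lemma 2.1 uses Lipschitz truncation as in [AF] and [Le]. It is related to the measure data estimates of [DHM].
- Lemma A.3 is a three annuli lemma in the spirit of [Si].
- Paying for branching with a superlinear power of the mass is an idea also used in Stolyarov's proof of Maz'ya's $\Phi$-inequalities [St].

## 2. Proof of Theorems 1.1, 1.3 and 1.4

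### 2.1. Proof of Theorem 1.3

Write $t=\log(1/|x|)$, $\theta=x/|x|$ and $S=S^{n-1}$. If $Z$ is homogeneous of degree $k-n$, then
$$\int Z\cdot\nabla^k\varphi\,dx=\int_SZ\cdot\Big(\int_0^\infty r^k\nabla^k\varphi(r\theta)\,\frac{dr}r\Big)d\theta .\tag{2.1}$$
For $\varphi\in C_c^\infty(\mathbb R^n\setminus\{0\})$ the inner integral is $\nabla^k$ of a $0$-homogeneous function, and every smooth $0$-homogeneous function occurs. For $\varphi=\chi e$ with $e\in\mathbb R^m$ it is $\nabla^k(te)$.

Hence $W_{z,v}$ is a critical point of the convex functional $W\mapsto\int_SF_0(z,\nabla^k(vt+W))$. It is the unique minimizer once we normalize its mean to zero. Moreover $\int X(z,\nabla^kG_{z,v})\nabla^k\chi=\ell_v$.

Since $|\partial_r^kG_{z,v}|=(k-1)!\,|v|\,r^{-k}$, the tensor $\nabla^kG_{z,v}$ has no zeros for $v\ne0$. So the linearized operator
$$\mathcal L=(-1)^k|x|^n\operatorname{div}^k\big(F_0''(z,\nabla^kG_{z,v})\nabla^k\,\cdot\,\big)$$
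is smooth, elliptic and independent of $t$. On functions of $\theta$ it is symmetric, and its kernel consists of the constants. By the implicit function theorem $W_{z,v}$ is smooth in $(z,v)$ for $v\neq0$. It is $1$-homogeneous in $v$, and
$$\ell_{vv}[e,e]=\int_SF_0''\big[\nabla^k(e\cdot\partial_vG),\nabla^k(e\cdot\partial_vG)\big]\gtrsim|v|^{p-2}|e|^2 .$$

Let $\Sigma^d$ be the class of smooth functions of $(z,v,\theta)$, for small $v\ne0$, all of whose derivatives $\partial_z^\alpha\partial_\theta^\beta\partial_v^\gamma$ are $O(|v|^{d-|\gamma|})$. We make the ansatz
$$U=z(t)+W(z(t),v(t),\theta),\qquad \dot z=v,\quad\dot v=V(z,v),$$
with $W-W_{z,v}\in\Sigma^2$ and $V\in\Sigma^2$. Then $\partial_t$ acts as $v\cdot\partial_z+V\cdot\partial_v$ and maps $\Sigma^d$ to $\Sigma^{d+1}$. The Euler–Lagrange expression of $U$, multiplied by $|x|^n$, is a function $\mathcal E(z,v,\theta)$. By (1.1) and (G) it lies in $\Sigma^p$.

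Suppose $\mathcal E\in\Sigma^{p-2+d}$ with $d\ge2$, and add $W',V'\in\Sigma^d$ to $W,V$. Modulo $\Sigma^{d+1}$, the jet of $U$ changes by the jet at $t=0$ of $W'+\phi$, where
$$\phi=t\,V'\cdot\partial_vW_{z,v}+\tfrac12t^2V' .$$
So $\mathcal E$ changes by $\mathcal LW'+\mathcal L\phi$ modulo $\Sigma^{p-1+d}$.

Now $\partial_t\phi=V'\cdot\partial_vG_{z,v}$ is annihilated by $\mathcal L$ and has linearized flux $\ell_{vv}V'$. Therefore $\mathcal L\phi$ is independent of $t$, and $\int_S\mathcal L\phi=-\ell_{vv}V'$. We take $V'=\ell_{vv}^{-1}\int_S\mathcal E$ and then solve $\mathcal LW'=-\mathcal E-\mathcal L\phi$ on $S$. After finitely many steps $\mathcal E\in\Sigma^{2p}$.

By scale invariance $\mathbf L=\int_S|x|^nL[U]\,d\theta$ does not depend explicitly on $t$. Its Noether energy is
$$\mathbf H=\sum_{1\le i\le l\le k}\Big\langle(-\partial_t)^{l-i}\frac{\delta\mathbf L}{\delta(\partial_t^lU)},\,\partial_t^iU\Big\rangle-\mathbf L .$$
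It satisfies $\partial_t\mathbf H=-\int_S\mathcal E\cdot\partial_tU\in\Sigma^{2p+1}$. Modulo $\Sigma^{p+1}$ we have $\mathbf H=v\cdot\ell_v-\ell=H(z,\ell_v)$. Thus $I=\mathbf H^{1/p'}$ satisfies $I-|\ell_v|_z\in\Sigma^p$ and $\partial_tI\in\Sigma^{2p}$.

Finally, if $(z,v)$ are the data at $t=0$, then $z_0[U]-z\in\Sigma^1$ and $Q_0[U]-\ell_v\in\Sigma^p$. So $(z,\ell_v)\mapsto(z_0[U],Q_0[U])$ is a $C^1$-small perturbation of the identity for the metric $|dz|+|dQ|/|Q|$. We may therefore use $(z_0[U],Q_0[U])$ as parameters. Assertion 1 is then the flow property of the ordinary differential equation. Assertions 2–4 follow from the symbol estimates and $|v|\approx b$. ∎

### 2.2. Proof of Theorem 1.4

#### 2.2.1. Some facts on maximal functions

Let $g=|\nabla^ku|$, which we may assume is not identically zero. Let $M$ be the uncentred maximal operator, and put
$$h=(Mg^s)^{1/s},\qquad\Omega_\lambda=\{h>\lambda\},\qquad f=-L_0[u],\qquad q(\eta)=\int f\eta .$$
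Then $\|h\|_p\lesssim\varepsilon$ and $a(B)\lesssim\varepsilon$. For a ball of radius $r$ we have $((Mg)^s)_B\lesssim(a(B)r^{-k})^s$.

We write $o(1)$ for quantities that tend to zero with $\varepsilon$ when all other constants are fixed. Implicit constants never depend on $K$.

For $l<k$, $|\nabla^lu|$ is bounded by a multiple of the Riesz potential of order $k-l$ of $g$. Splitting the potential dyadically gives, for $1\le l\le k$,
$$|\nabla^lu|\lesssim\varepsilon^{1-l/k}(Mg)^{l/k},\qquad r^l\,|\nabla^lu|_B\lesssim\sum_{i\ge0}2^{-il}a(2^iB),\qquad |u-u_B|_B\lesssim a(B)^{1/k}.\tag{2.2}$$
In particular $u_B$ is close to $\mathcal K$ for $B\subset B_0$, and we set $\|Q\|_B=|Q|_{u_B}$. On $B_0$ it follows from (1.1) that, for $z$ near $\mathcal K$,
$$|L_l[u]|\lesssim(Mg)^{p-l/k},\qquad|L_k[u]-X(z,\nabla^ku)|\lesssim(o(1)+|u-z|)(Mg)^{p-1}.\tag{2.3}$$

Let $\mu=\Lambda(Mg)^p\,dx$, and consider the statement
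$$|q(\eta)|\le[\eta]_B\big(\mu(B^*)+Ka(B)^p\big)\quad\text{for all $B,\eta$ as in Theorem 1.4.}\tag{H}$$
By (2.3) it holds for some $\Lambda=\Lambda_0\lesssim1$. We shall show that if it holds for some $\Lambda\le\Lambda_0$, then it holds for $\Lambda/2$. From now on we assume (H), with $0\le\Lambda\le\Lambda_0$. All our assumptions are invariant under translations and dilations.

If $\lambda r^k/a(B)$ is large, the weak type inequality gives $|\Omega_\lambda\cap5B|\lesssim(a(B)/\lambda r^k)^s|B|$. So every ball in $\Omega_\lambda$ that meets $4B$ has radius
$$\lesssim(a(B)/\lambda r^k)^{s/n}\,r .\tag{2.4}$$
Consequently, for $Z\subset4B$ with $r/100$-neighbourhood $Z'$,
$$\lambda^s|\Omega_\lambda\cap Z|\lesssim\int_{Z'\cap\{g>\lambda/2\}}g^s.\tag{2.5}$$

For an open set $\Omega\ne\mathbb R^n$ we use Whitney balls $E_i$ of radii $r_i\approx\operatorname{dist}(E_i,\Omega^c)$, such that the balls $1000E_i$ lie in $\Omega$ and have bounded overlap. Let $\phi_i\ge0$ be a subordinate partition of unity with $[\phi_i]_{E_i}\lesssim1$. The *truncation of $u$ on $\Omega$* is
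$$\tilde u=u+\sum_i\phi_i(P_i-u),$$
where $P_i$ is the averaged Taylor polynomial of $u$ of degree $k-1$ on $E_i$. It lies in $W^{k,p}_{loc}$, and its derivatives up to order $k$ agree with those of $u$ almost everywhere off $\Omega$.

Suppose $h\lesssim\lambda$ at some point within distance $Cr_i$ of $E_i$, as happens for $\Omega=\Omega_\lambda$. Then $a(E_i)\lesssim\lambda r_i^k$. If also $200E_i\subset B_0$, then for every $\varphi\in W^{k,\infty}$
$$((Mg)^s)_{E_i}\lesssim\lambda^s,\qquad\sup_{E_i}|\nabla^k\tilde u|\lesssim\lambda,\qquad|q(\phi_i\varphi)|\lesssim[\varphi]_{E_i}\big(\mu(200E_i)+K\lambda^p|E_i|\big).\tag{2.6}$$
For the last bound, write each component of $\phi_i\varphi$ as a difference of two nonnegative functions supported in $2E_i$, and apply (H).

#### 2.2.2. A weak type estimate

**Lemma 2.1.** *There are $\gamma_0,\gamma_1>0$ such that for every ball $B$ of radius $r$ with $4B\subset B_0$, every $\lambda>0$ and every ball $B'\subset B$ of radius $r'$,*
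$$\lambda^p|\Omega_\lambda\cap B|\lesssim\big(a(B)/\lambda r^k\big)^{\gamma_0}a(B)^p+\mu(2B)^{p'},\tag{2.7}$$
$$a(B')\lesssim(r'/r)^{\gamma_1}a(B)+\mu(2B)^{1/(p-1)}.\tag{2.8}$$

*Proof.* Let $\Gamma$ be large. Let $E$ be a Whitney ball of $\Omega_{\lambda_1}$ with $4E\subset B_0$, and let $\Gamma\lambda_1\le\lambda\le\Gamma^3\lambda_1$. We claim that
$$\int_{\lambda_1}^\lambda\tau^{p-1}|\Omega_\tau\cap E|\,d\tau\le C\big(\lambda_1^p|E|+\lambda^p|\Omega_\lambda\cap4E|\big)+C_\Gamma\,\mu(4E)^{p'}.\tag{2.9}$$

Rescale so that $E=B_1$. Then $\lambda_1\lesssim\|h\|_p\lesssim\varepsilon$. The truncation $\tilde u$ on $\Omega_\lambda$ satisfies $\|\nabla^k\tilde u\|_{L^s(B_3)}\lesssim\lambda_1$. Since $s\ge n/(k+1)$, there is a polynomial $P$ of degree less than $k$ with $\|\tilde u-P\|_{W^{k-1,p}(B_3)}\lesssim\lambda_1$.

Take a cutoff $\zeta\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and put $\varphi=\zeta^n(\tilde u-P)$. Then $\|\varphi\|_{W^{k,\infty}}\lesssim\lambda$, and Young's inequality gives
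$$\int X(u_E,\nabla^k\tilde u)\cdot\nabla^k\varphi\ge c\int_{B_2}|\nabla^k\tilde u|^p-C\lambda_1^p .$$
We subtract (1.2) from the left side. By (2.2) and (2.3), the complement of $\Omega_\lambda$ contributes $o(1)\lambda^p$. By (2.6), the set $\Omega_\lambda$ contributes at most
$$C\lambda^p|\Omega_\lambda\cap B_4|+C\lambda\big(\mu(B_4)+K\lambda^p\big).$$
Here $K\lambda=o(1)$ and $\lambda\mu(B_4)\le\lambda_1^p+C_\Gamma\mu(B_4)^{p'}$. Using (2.6) once more, $\int_{B_2}\min(g^p,\lambda^{p-s}g^s)$ is bounded by the right side of (2.9). Integrating (2.5) proves the claim.

Now let $B=B_1$ and $a=a(B)$, and put
$$\Phi(\rho,\lambda)=\sup_{\lambda'>\lambda}\int_{\lambda'}^{\Gamma\lambda'}\tau^{p-1}|\Omega_\tau\cap B_\rho|\,d\tau\le\|h\|_p^p .$$
Let $\rho'=\rho+C(a/\lambda)^{s/n}\le2$ and $\lambda'>\Gamma\lambda$. Each of the intervals $[\lambda'/\Gamma,\lambda']$ and $[\Gamma\lambda',\Gamma^2\lambda']$ contains a level $\tau$ with $\tau^p|\Omega_\tau\cap B_{\rho'}|\le\Phi(\rho',\lambda)/\log\Gamma$. We use these two levels in (2.9) and sum over the Whitney balls meeting $B_\rho$. By (2.4), for a fixed large $\Gamma$,
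$$\Phi(\rho,\Gamma\lambda)\le\tfrac12\Phi(\rho',\lambda)+C\mu(B_2)^{p'}.\tag{2.10}$$
The levels below $\Gamma^2\lambda$ contribute at most $C\lambda^p$. So for $1\le\rho<\rho'\le2$,
$$\Phi(\rho,0)\le\tfrac12\Phi(\rho',0)+C(\rho'-\rho)^{-np/s}a^p+C\mu(B_2)^{p'}.$$
The usual absorption lemma [G, Lemma 6.1] gives $\Phi(\frac32,0)\lesssim a^p+\mu(B_2)^{p'}$.

Next we iterate (2.10) along $\lambda=C\Gamma^ia$. The increments of $\rho$ have sum at most $\frac12$, so
$$\Phi(1,C\Gamma^ia)\lesssim2^{-i}a^p+\mu(B_2)^{p'}.$$
This implies (2.7), which is trivial for $\lambda\lesssim a$.

For (2.8), note that $B'\subset\Omega_\lambda$ with $\lambda=a(B')/(2r'^k)$. If $\lambda\le a\,r'^{-k/2}$, the claim is immediate. Otherwise it follows from (2.7). ∎

#### 2.2.3. The conservation law for weak solutions

Put $\omega_j=\chi_j-\chi_{j+1}\ge0$.

**Lemma 2.2.** *Let $0<\kappa\lesssim\varepsilon^p$ and $\alpha=\kappa^{1/(p-1)}$. Suppose that $B_{\alpha^{-2}}\subset B_0$, that $\mu(B_{\alpha^{-2}})\le\kappa$, and that $a(B)\lesssim\alpha$ for all $B\subset B_{\alpha^{-2}}$. Then there is an open set $\Omega\not\ni0$ whose Whitney balls meeting $B_1$ satisfy $\sum_i a(E_i)^p\lesssim\kappa^{p'}$ and, for every $J\ge0$,*
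$$\|q(\chi)\|_{B_1}\le\|q(\chi_J)\|_{B_{2^{-J}}}+\sum_{0\le j<J}\sum_i\|q(\phi_i\omega_j)\|_{E_i}+C\kappa^{1+1/n}.\tag{2.11}$$

It is essential that the fluxes on the right carry the constant $1$ and that $C$ does not depend on $J$.

*Proof.* We choose first $T$ large, then $\Gamma$ large, and then $\varepsilon$ small. Until the end of Step 2, constants do not depend on $\Gamma$. The symbol $\lesssim_T$ allows dependence on $T$. The notation $\Psi_b,\psi_b,\mathcal W,\operatorname{osc}_i$ is defined in the Appendix.

**Step 1: comparison maps.** Let $\lambda=\Gamma\alpha$, and let $\tilde u$ be the truncation of $u$ on
$$\Omega=\{x\ne0:\ h(x)>\lambda|x|^{-k}\}.$$
We work in $0<|x|<2^{3T}$. By (2.4) the Whitney balls are much smaller than their distance to $0$, and (2.6) holds with $\lambda|x|^{-k}$ in place of $\lambda$. Since $\tilde u=u$ on most of each annulus, (2.2) gives $|x|^l|\nabla^l\tilde u|\lesssim\lambda$ for $1\le l\le k$. Define
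$$z_j=z_j[\tilde u],\qquad Q_j=Q_j[u]=q(\chi_j),\qquad b_j=|Q_j|^{1/(p-1)},\qquad U_j=U_{z_j,Q_j}(2^j\cdot).$$
By (2.3) we have $b_j\lesssim\alpha$ and $b_j^p\lesssim\int_{A_j}(Mg)^p$. Hence
$$\sum_jb_j^{2p}\lesssim\alpha^p.\tag{2.12}$$
We further set
$$\sigma_j=\int_\Omega f\omega_j,\qquad\beta_j=\lambda^p\int_{\Omega\cap A_j}\frac{dx}{|x|^n},\qquad y_j=b_j^{2p}+\sum_{|i-j|\le T+2}\big(\lambda\mu(A_i)+\beta_i\big),$$
$$D^j_i=\int_{A_{j+i}}\Psi_{b_j}\big(\mathcal W(\tilde u-U_j)\big)\frac{dx}{|x|^n},\qquad D^j=\sum_{|i|\le T}D^j_i,\qquad e_j=b_j^{p-1}\operatorname{osc}_j(\tilde u-U_j).$$
Each of $\beta_j,y_j,D^j,e_j$ is $\lesssim_T\lambda^p$.

To estimate these at one index we rescale so that $j=0$. We then write $U,b,y,D,\Psi,\psi$ without the index and put $w=\tilde u-U$. This map has mean zero on $A_0$. By (1.2) and (2.6), for $\varphi\in W^{k,\infty}$ vanishing outside $\mathbb A_T$ and $|i|\le T$,
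$$\Big|\sum_{l\ge0}\int(L_l[\tilde u]-L_l[U])\cdot\nabla^l\varphi\Big|\lesssim_T\frac y\lambda\|\varphi\|_{W^{k,\infty}},\qquad|Q_0[\tilde u]-Q_0[U]|+|\sigma_i|\lesssim_T\frac y\lambda .\tag{2.13}$$

Let $\tau=|w|+\mathcal W(w)\lesssim_T\lambda$. By Poincaré's inequality, $\int_{\mathbb A_T}\Psi(\tau)\lesssim_TD$. Put $Y=X(z_0,\nabla^k\tilde u)-X(z_0,\nabla^kU)$, and let $L_l'$ be the linearization of $L_l$ at $U$. On $\mathbb A_T$ we have
$$|L_k[\tilde u]-L_k[U]-Y|+\sum_{l<k}|L_l[\tilde u]-L_l[U]|\le o(1)\,\psi(\tau),\tag{2.14}$$
$$|L_l[\tilde u]-L_l[U]-L_l'w|\lesssim_T\begin{cases}\Psi(\tau),&l=0,\\ \Psi(\tau)/b,&l\ge1,\ b>0.\end{cases}\tag{2.15}$$
To see this, distinguish two cases.

- Where $\tau\ge c_Tb$, both jets are $O(\tau)$. Then $L_l=O(\tau^p)$ for $l<k$, while $L_k-X(z_0,\cdot)=o(1)\tau^{p-1}$ and $X=O(\tau^{p-1})$.
- Where $\tau<c_Tb$, we have $|\xi_k|\approx b$ on the segment joining the two jets, and Taylor's formula applies. The first derivatives of $L_l$ for $l<k$, and of $L_k-X(z_0,\cdot)$, are $O(b^{p-1})$. The second derivatives of $L_l$ are $O(b^{p-3})$, and those of $L_0$ are $O(b^{p-2})$.

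For $0<i\le T$ we have
$$Q_0-Q_i=\sum_{0\le l<i}\sigma_l-\int L_0[\tilde u](\chi_0-\chi_i)+O(y),$$
$$Q_0-Q_i[U]=-\int L_0[U](\chi_0-\chi_i)+O(y).$$
We subtract, use (2.15), and integrate the linear term by parts. This gives
$$\Big|Q_i[U]-Q_i-\sum_{0\le l<i}\sigma_l\Big|\lesssim_Tb^{p-1}\|w\|_{L^1}+D+y,\qquad|z_i[U]-z_i|\lesssim_T\|w\|_{L^1},\tag{2.16}$$
with the norms taken over $A_0\cup\dots\cup A_i$. The analogous estimate holds for $-T\le i<0$.

**Step 2: the quadratic error.** We show that
$$\sum_{j\ge0}(D^j+y_j)\lesssim_T\lambda^p .\tag{2.17}$$
Apply Lemma A.2 to $w$ and $Y$. Its test function is the sum of a function vanishing outside $\mathbb A_T$ and a constant vector times $\chi$. Both parts are $\lesssim_T\lambda$ in $W^{k,\infty}$. So (2.13), (2.14) and Young's inequality give
$$D\le C(D^0_{-T}+D^0_T)+o(1)D+C_Ty .\tag{2.18}$$

We now change the comparison map. We have $b^{p-1}t\lesssim\lambda\psi(t)$ for $t\lesssim\lambda$, and $\Psi^*(t)\lesssim\lambda t$ for $t\lesssim\lambda^{p-1}$. Therefore (2.13), (2.16) and Jensen's inequality imply
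$$\Psi^*(|Q_i[U]-Q_i|)+b\,\Psi(|z_i[U]-z_i|)\le o(1)D+C_Ty .$$
Let $d_i=\psi^{-1}(|Q_i[U]-Q_i|)$. By assertions 1 and 4 of Theorem 1.3,
$$\mathcal W(U_i-U)\lesssim d_i+b\,|z_i[U]-z_i|\quad\text{on }A_i\cup A_{i+1}.\tag{2.19}$$
Also $b_i$ differs by $O(d_i)$ from $|Q_i[U]|^{1/(p-1)}\approx b$. By the change of shift in Lemma A.1, each of $D^0_i$ and $D^i_0$ is at most $C$ times the other plus $o(1)D+C_Ty$. So (2.18) yields, for every $j\ge0$,
$$D^j+\sum_{|i|\le T}D_0^{j+i}\le C\big(D_0^{j-T}+D_0^{j+T}\big)+C_Ty_j,$$
with $C$ independent of $T$. We sum over $0\le j\le J$ and fix $T>2C$, also large enough for Lemma A.3. The first term on the right is absorbed, up to end terms of size $C_T\lambda^p$. Using (2.12) and $\lambda\kappa\le\lambda^p$, we obtain
$$\sum_{j=0}^J(D^j+y_j)\lesssim_T\lambda^p+\sum_{j=0}^J\beta_j .\tag{2.20}$$

It remains to bound $\beta_j$, say for $j=0$. Let $\lambda_1=C\alpha$, with $C$ so large that (2.5) applies and $|\nabla^kU|\le\lambda_1/4$ on $\mathbb A_1$. Apply (2.7) on the Whitney balls of $\Omega_{\lambda_1}$ that meet $A_0$, and then use (2.5). We get
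$$\beta_0\lesssim\Gamma^{-\gamma_0}\lambda_1^{p-s}\int_{\mathbb A_1\cap\{g>\lambda_1/2\}}g^s+\mu(\mathbb A_1)^{p'}\lesssim\Gamma^{-\gamma_0}(D+y)+\alpha\,\mu(\mathbb A_1).$$
In the last step we used (2.6) on $\Omega$, and $g\approx|\nabla^kw|$ on the rest of the domain of integration. For large $\Gamma$ the last sum in (2.20) can thus be absorbed. This proves (2.17). From now on $T$ and $\Gamma$ are fixed.

**Step 3: the linear error.** We claim that
$$e_j\le\tfrac12\max_{|i|\le T}e_{j+i}+C(D^j+y_j).\tag{2.21}$$
Let $j=0$ and let $C'$ be large. If $b^p\le C'(D+y)$, the claim follows from $b^{p-1}t\lesssim b^p+\Psi(t)$.

Otherwise $\|w\|_{L^1(\mathbb A_T)}\lesssim b$, and (2.13) and (2.16) give
$$|Q_i[U]-Q_i|\lesssim b^{p-1}\|w\|_{L^1(\mathbb A_T)}+(D+y)/b .$$
As $Q_i[U]=Q_0+O(b^p)$, the ratios $b_i/b$ are as close to $1$ as we wish. By (2.19),
$$\operatorname{osc}_i(U_i-U)\lesssim b\|w\|_{L^1(\mathbb A_T)}+b^{1-p}(D+y).$$
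Since $\|w\|_{L^1(\mathbb A_T)}\lesssim\max_{-T\le i<T}\operatorname{osc}_iw$ and $b=o(1)$, it follows that
$$b^{p-1}\max_{-T\le i<T}\operatorname{osc}_iw\le2\max_{|i|\le T}e_i+C(D+y).$$
By (2.13) and (2.15), Lemma A.3 applies with $\delta=C(D+y)/b$. This proves (2.21).

We iterate (2.21) until the index becomes negative, where $e_i\lesssim\lambda^p$. This gives
$$e_j\lesssim2^{-j/T}\lambda^p+\sum_{l\ge0}2^{-l}\sum_{i\ge0,\ |i-j|\le lT}(D^i+y_i).$$
By (2.17), $\sum_{j\ge0}e_j\lesssim\lambda^p$.

**Step 4: conclusion.** Combine assertions 3 and 4 of Theorem 1.3 with (2.16) for $i=1$ and the triangle inequality for $|\cdot|_z$. Since $\lambda|\sigma_j|\lesssim y_j$, we get
$$I(z_j,Q_j)\le I(z_{j+1},Q_{j+1})+|\sigma_j|_{z_{j+1}}+C(e_j+D^j+y_j).$$
By Steps 2 and 3 the errors have sum $O(\kappa^{p'})$.

Next, $\sigma_j=\sum_iq(\phi_i\omega_j)$. If $E_i$ meets the support of $\omega_j$, then (2.2), summed over the dyadic dilates of $E_i$, gives $|u_{E_i}-z_{j+1}|\lesssim\lambda^{1/k}$. By (2.17) and (2.6),
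$$\sum_ia(E_i)^p\lesssim\kappa^{p'},\qquad\sum_{i,j}|q(\phi_i\omega_j)|\lesssim\kappa+K\kappa^{p'}\lesssim\kappa .$$
So passing to the norms $\|\cdot\|_{E_i}$ costs $C\lambda^{1/k}\kappa\lesssim\kappa^{1+1/n}$. Replacing $I$ by the norms in (2.11) at $j=0$ and $j=J$ costs no more, because $|Q_j|\lesssim\kappa$. ∎

#### 2.2.4. Proof of Theorem 1.4

Let $\Lambda>0$, and put $\gamma=1/(2n)$ and $c(B)=a(B)^p+\mu(B^*)^{1+\gamma}$. By a *pair* $(B,\eta)$ we mean a ball and a function as in Theorem 1.4. We write $[\eta]=[\eta]_B$.

**Lemma 2.3.** *There is $\vartheta<1$ such that for every pair $(B,\eta)$ there are countably many pairs $(B^i,\eta_i)$ with*
$$\sum\eta_i\le\eta,\qquad\sum[\eta_i]|B^i|\le\tfrac12[\eta]|B|,\qquad\sum[\eta_i]c(B^i)\le\vartheta[\eta]c(B),$$
$$\|q(\eta)\|_B\le\sum\|q(\eta_i)\|_{B^i}+C[\eta]c(B).$$

*Proof.* We may assume that $B=B_1$ and $[\eta]=1$. Put $a=a(B)$, $\kappa=\mu(B^*)=o(1)$ and $\alpha=\kappa^{1/(p-1)}$, and restrict $\mu$ to $B^*$. By (2.8) there is a constant $\nu>2/(p-1)$ such that $a(B')\lesssim\alpha$ for all $B'\subset4B$ of radius at most $\kappa^\nu\alpha^{-2}$.

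*A basic splitting.* Let $\kappa^{3\nu}\le\theta\le\kappa^\nu$. Let $S_l$ be a bounded number of balls of radius $\theta$, with the $S_l^*$ disjoint. Let $\chi^l$ be the copy of $\chi$ on $S_l$, and put
$$c_l=\inf_{S_l}\eta,\qquad\eta'=\eta-\sum c_l\chi^l\ge0 .$$
Note that $S_l\subset B$ if $c_l>0$.

Let $\lambda$ be a large fixed power of $1/\kappa$, and let $E_i$ be the Whitney balls of $\Omega_\lambda$ that meet $B$. By (2.4) and (2.7), their radii are at most $\kappa^{4\nu}$, and
$$\sum a(E_i)^p\lesssim\lambda^p|\Omega_\lambda\cap2B|\lesssim\kappa^{p'},\qquad\int_{B\setminus\Omega_\lambda}|f|\lesssim a^p+\kappa^{p'}\log\tfrac1\kappa .$$
We have $[\eta'\phi_i]\lesssim1$, and $[\eta'\phi_i]\lesssim\theta$ if $E_i\subset\frac12S_l$ for some $l$.

A ball of radius $\tau\in[r_i,1]$ concentric with $E_i$ has $a(\cdot)\lesssim\min(\tau^{\gamma_1}a+\alpha,\ \lambda\tau^k)$. Summing (2.2) over dyadic $\tau$ gives
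$$|u_{E_i}-u_B|\lesssim a^{1/k}+\alpha^{1/k}\log\tfrac1\kappa .$$
The same bound holds for the balls $S_l\subset B$. By (H), the fluxes of all pieces have total size $\lesssim\kappa$. Since $a^{1/k}\kappa\le a^p+\kappa^{n/(n-1)}$, the triangle inequality gives
$$\|q(\eta)\|_B\le\sum_l\|q(c_l\chi^l)\|_{S_l}+\sum_i\|q(\eta'\phi_i)\|_{E_i}+C(a^p+\kappa^{1+1/n}).\tag{2.22}$$
Terms with $c_l=0$ are omitted. This argument only used $\mu(B^*)\le\kappa$.

Fix a small $\delta>0$. Let $B_\rho(x_0)$ be a ball of smallest radius with mass at least $(1-\delta)\kappa$. Since $\mu$ is absolutely continuous, $\rho>0$.

*Case 1: $\rho>\kappa^{2\nu}$.* Call a ball *heavy* if its mass is at least $\delta^{1+1/\gamma}\kappa$. A maximal disjoint family of heavy balls of radius $\kappa^{3\nu}$ has at most $\delta^{-1-1/\gamma}$ members. Enlarge them ten times. As long as two of the starred balls meet, drop one of the two and multiply all radii by $1000$.

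We end with balls $S_l$ of radius $\theta\le C_\delta\kappa^{3\nu}$, with the $S_l^*$ disjoint, such that every heavy $E_i^*$ lies in some $\frac12S_l$. We use (2.22) with these balls. Since $100\theta<\rho$, we have $\mu(S_l^*)\le(1-\delta)\kappa$. The balls $S_l$, the balls $E_i$ with $E_i^*$ not heavy, and the remaining $E_i$ give the three terms in
$$\sum[\eta_i]\,\mu\big((B^i)^*\big)^{1+\gamma}\le\big((1-\delta)^\gamma+C\delta^{1+\gamma}+o(1)\big)\kappa^{1+\gamma}.\tag{2.23}$$
Here $C$ does not depend on $\delta$.

*Case 2: $\rho\le\kappa^{2\nu}$.* Use (2.22) with the single ball $S_1=B_\theta(x_0)$, where $\theta=\kappa^\nu$. If $c_1>0$, split $c_1\chi^1$ further by Lemma 2.2, with $J$ chosen so that $8\rho\le2^{-J}\theta<16\rho$.

The Whitney pieces whose starred ball meets $B_\rho(x_0)$ come from (2.22) and have $[\eta'\phi_i]\lesssim\theta$. The starred balls of all other Whitney pieces, from both splittings, have bounded overlap and lie in a set of mass at most $\delta\kappa$. So the Whitney pieces contribute $(C\delta^{1+\gamma}+o(1))\kappa^{1+\gamma}$ to the left side of (2.23).

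To the remaining piece, on $B_{2^{-J}\theta}(x_0)$, we apply the procedure of Case 1 after rescaling, keeping the same $\kappa$. The new balls $S_l^*$ have radius less than $\rho$. So (2.23) holds again.

In both cases $\sum[\eta_i]a(B^i)^p\le C_\delta\kappa^{p'}=o(1)\kappa^{1+\gamma}$ and $\sum[\eta_i]|B^i|=o(1)$. It remains to fix $\delta$ with $(1-\delta)^\gamma+C\delta^{1+\gamma}<1$. ∎

We apply Lemma 2.3 repeatedly. The errors form a geometric series. The sum $\eta^{(d)}$ of the pieces of generation $d$ satisfies $0\le\eta^{(d)}\le\eta$ and $\int\eta^{(d)}\le2^{-d}[\eta]|B|$. The fluxes of these pieces therefore have total size at most $C\int|f|\eta^{(d)}$, which tends to zero because $f\in L^1(B_0)$. Hence
$$|q(\eta)|\le C_*[\eta]\big(a(B)^p+\mu(B^*)^{1+\gamma}\big),$$
with $C_*$ independent of $K$ and $\Lambda$.

Take $K=C_*$. Then take $\varepsilon$ so small that the preceding arguments apply and $C_*\mu(\mathbb R^n)^\gamma\le\frac12$ for all $\Lambda\le\Lambda_0$. Thus (H) for $\Lambda$ implies (H) for $\Lambda/2$. By iteration (H) holds with $\Lambda=0$, and this is Theorem 1.4. ∎

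### 2.3. Proof of Theorem 1.1

The norms $\|\nabla^lu\|_{n/l}$, $1\le l\le k$, are scale invariant and are small on small balls. Rescale such a ball to $B_2$. Replace $u$ by $u_{B_2}+\chi(\cdot/2)(u-u_{B_2})$, which agrees with $u$ on $B_1$.

Theorem 1.4 applies with $B_0=B_1$, so Lemma 2.1 holds with $\mu=0$. By (2.8) and (2.2), the mean oscillation of $u$ on any ball of radius $r$ in $B_{1/4}$ is $O(r^{\gamma_1/k})$. Campanato's criterion gives Hölder continuity. ∎

## 3. Proof of Theorem 1.5

We first remove the constraint. Choose Euclidean norms on $\mathbb V$, depending smoothly on $z\in N$, for which $\mathcal A(z)$ is an isometry on tensors with values in $T_zN$.

The function $F^{2/p}$ is $2$-homogeneous with positive definite Hessian. Let $\Theta(z,\zeta)$ be a regularized maximum of $F^{2/p}$ and $1+c|\zeta|^2$, with $c>0$ small. It is smooth and uniformly convex in $\zeta$, and it equals $F^{2/p}$ for large $\zeta$. Put
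$$\tilde F(z,\zeta,\zeta')=|\zeta'|^p\big(\Theta(z,\zeta/|\zeta'|)+C\big)^{p/2}.$$
This function extends smoothly to $(\zeta,\zeta')\ne0$. It is $p$-homogeneous, is even in $\zeta'$, and equals $F$ for $\zeta'=0$. For large $C$ the Hessian of $\tilde F^{2/p}$ is positive definite, and hence so is that of $\tilde F$. In case (b) we take $\tilde F=F+|\zeta'|^2$ instead.

On a tubular neighbourhood $O$ of $N$ define
$$\tilde L[u]=\tilde F\big(\pi(u),\,\mathcal D[\pi(u)],\,\nabla^k(u-\pi(u))\big)+R[\pi(u)].$$
By the chain rule $\tilde L$ has the form (1.1). Its linear part $\xi\mapsto(\mathcal A\,d\pi\,\xi,\ \xi-d\pi\,\xi)$ is injective, so $\tilde L$ is admissible. If $u$ has values in $N$, evenness in $\zeta'$ shows that $\int\tilde L[u+t\varphi]$ and $\int L[\pi(u+t\varphi)]$ have the same derivative at $t=0$. So constrained critical points of $L$ are critical points of $\tilde L$.

Each of the properties (a), (b), (c) passes to $\tilde L$. It remains to verify (G) for this Lagrangian, whose principal part we again call $F_0$.

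(a) Take $G=v\log(1/|x|)$. Then $|x|^n\operatorname{div}^kX(z,\nabla^kG)$ is invariant under rotations and dilations, hence constant. By (2.1), applied to radial test functions, this constant is zero.

(b) Minimize $\int_SF_0(z,\nabla^k(vt+W))$ over $W\in W^{k,p}(S)$ with mean zero. By (2.1) the resulting $G$ is a weak solution on $\mathbb R^n\setminus\{0\}$. The system is linear and elliptic with constant coefficients, so $G$ is smooth.

(c) Construct $G$ as in (b), with $v\ne0$, and put $Z=|\nabla G|^{(n-2)/2}\nabla G$. On balls away from the origin, difference quotients give the standard Caccioppoli inequality
$$\int_{B}|\nabla Z|^2\lesssim r^{-2}\int_{2B}|Z-Z_{2B}|^2 .$$
By the Sobolev–Poincaré inequality and Gehring's lemma [G, Chapter 6], $Z\in W^{1,2+\delta}_{loc}$ for some $\delta>0$. Since $Z$ is homogeneous and $\dim S\le2$, it is Hölder continuous on $S$. As $\nabla G$ has no zeros, Schauder theory shows that $G$ is smooth.

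Theorem 1.1 now applies to $\tilde L$. ∎

## A. Appendix

This appendix contains the estimates on annuli used in Section 2.2.3. For $b\ge0$ let
$$\psi_b(t)=(b+t)^{p-2}t,\qquad\Psi_b(t)=\int_0^t\psi_b ,$$
and let $\Psi_b^*$ be the convex conjugate. We also set
$$\mathcal W(w)=\sum_{l=1}^k|x|^l|\nabla^lw|,\qquad\operatorname{osc}_iw=\int_{A_i\cup A_{i+1}}|w-w_{A_i}|\,\frac{dx}{|x|^n}.$$

**Lemma A.1** (standard, see [DE]). *With constants independent of $b$, the functions $\Psi_b$ and $\Psi_b^*$ are doubling, and*
$$\Psi_b^*(\psi_b(t))\approx\Psi_b(t)\approx t\psi_b(t),\qquad\psi_b^{-1}(t)\approx(b^{p-1}+t)^{p'-2}t,$$
$$\Psi_{b'}(t)\lesssim\Psi_b(t)+\Psi_b(|b-b'|),\qquad \Psi_b(|b-b'|)\approx\Psi_{b'}(|b-b'|).$$
*On a fixed annulus $A$ we have $\int_A\Psi_b(|w-w_A|)\lesssim\int_A\Psi_b(|\nabla w|)$. Moreover*
$$(X(z,\xi+\xi')-X(z,\xi))\cdot\xi'\approx\Psi_{|\xi|}(|\xi'|),\qquad|X(z,\xi+\xi')-X(z,\xi)|\lesssim\psi_{|\xi|}(|\xi'|).$$

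**Lemma A.2.** *Let $\Psi=\Psi_b$ or $\Psi(t)=t^2$. Suppose $w\in W^{k,\infty}(\mathbb A_T)$ and $Y$ satisfy*
$$|x|^n\,Y\cdot\nabla^kw\gtrsim\Psi(|x|^k|\nabla^kw|),\qquad|x|^{n-k}|Y|\lesssim\Psi'(|x|^k|\nabla^kw|).$$
*Put $D_i=\int_{A_i}\Psi(\mathcal W(w))|x|^{-n}dx$ and $\varphi=\chi_{-T}(w-w_{A_{-T}})-\chi_T(w-w_{A_T})$. Then, with a constant independent of $T$ and $b$,*
$$\sum_{|i|\le T}D_i\lesssim D_{-T}+D_T+\Big|\int_{\mathbb A_T} Y\cdot\nabla^k\varphi\Big| .$$
*The function $\varphi-(w_{A_T}-w_{A_{-T}})\chi$ vanishes outside $\mathbb A_T$.*

*Proof.* The last statement is clear. For $|i|<T$ we have $\nabla^k\varphi=\nabla^kw$ on $A_i$. By the inequalities of Young and Poincaré, $\int_{A_{\pm T}}|Y||\nabla^k\varphi|\lesssim D_{\pm T}$. This bounds the contribution of $\nabla^kw$ to the sum.

For $1\le l<k$ and $r<\rho$ we have, along each ray,
$$r^l|\nabla^lw|(r)\le(r/\rho)^l\rho^l|\nabla^lw|(\rho)+\int_r^\rho(r/\tau)^l\,\tau^{l+1}|\nabla^{l+1}w|(\tau)\,\frac{d\tau}\tau .$$
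The kernel is integrable in $\log(\tau/r)$. We apply Jensen's inequality and average $\rho$ over the radii of $A_{-T}$. Downward induction on $l$ then bounds the lower derivatives. ∎

**Lemma A.3.** *For every sufficiently large $T$ there is $C$ such that the following holds for small $b>0$. Let $L'_l$ be the linearization of $L_l$ at $U_{z,Q}$, where $|Q|=b^{p-1}$. Let $w\in W^{k,\infty}(\mathbb A_T)$ have mean zero on $A_0$. Suppose that, for all smooth $\varphi$ compactly supported in the interior of $\mathbb A_T$,*
$$\Big|\sum_{l\ge0}\int L'_lw\cdot\nabla^l\varphi\Big|\le\delta\|\varphi\|_{C^k},\qquad\Big|\sum_{l\ge1}\int L'_lw\,\nabla^l\chi\Big|\le\delta .$$
*Then*
$$\operatorname{osc}_0w\le\tfrac14\max_{-T\le i<T}\operatorname{osc}_iw+Cb^{2-p}\delta .$$

*Proof.* It suffices to find one such $T$. If there is none, there are counterexamples with $T\to\infty$, with $b\to0$ as fast as we like, and with
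$$\max_i\operatorname{osc}_iw=1,\qquad\operatorname{osc}_0w\ge\tfrac14,\qquad b^{2-p}\delta\to0 .$$
By Theorem 1.3, along a subsequence the coefficients of $b^{2-p}L_l'$ converge smoothly on compact subsets of $\mathbb R^n\setminus\{0\}$. The limit is zero for $l<k$. For $l=k$ it is $F_0''(z,\nabla^kG_{z,v})\nabla^k$, for some $z$ and some $v\ne0$.

The maps $w$ are bounded in $L^1_{loc}$. The right sides of their normalized equations tend to zero in $W^{-k-1/2,r}_{loc}$ for $r>1$ close to $1$. By interior elliptic estimates, a subsequence converges in $L^1_{loc}$ to a smooth solution of $\mathcal Lw=0$. This solution has zero flux, bounded $\mathcal W(w)$, and $\operatorname{osc}_0w\ge\frac14$.

Apply Lemma A.2 to the limit, with $\Psi(t)=t^2$ and $Y=F_0''\nabla^kw$. The integral term vanishes, so $\sum_{|i|\le T}D_i\lesssim D_{-T}+D_T$ for all $T$. The right side is bounded, so $\sum_iD_i<\infty$. Then the right side tends to zero, and $w$ is constant. This contradicts $\operatorname{osc}_0w\ge\frac14$. ∎
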